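\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}

\title{Generators and growth rates \\ of topological full groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every minimal subshift, we show that the commutator subgroup of the topological full group is generated by two elements, of orders two and three, whose growth rate can be made arbitrarily close to one. These simple amenable groups therefore have non-uniform exponential growth. We also find the rank of every finitely generated subgroup containing the commutator subgroup, and we characterize the free minimal subshifts over finitely generated groups whose alternating full groups have uniform exponential growth.
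\end{abstract}

\section{Introduction}

This paper concerns generating sets of topological full groups and their growth rates. Let $\phi$ be a minimal homeomorphism of a Cantor set $X$. The homeomorphisms of $X$ which agree with a power of $\phi$ near each point form the topological full group $[[\phi]]$ of T. Giordano, I. F. Putnam and C. F. Skau \cite{GPS}. Its commutator subgroup is denoted by $D([[\phi]])$. We call $(X,\phi)$ a minimal subshift if it is conjugate to a subshift over a finite alphabet. For a finite subset $S$ of a group, let $B_S(R)$ be the set of products of at most $R$ elements of $S\cup S^{-1}$. The growth rate of $S$ is
\[
\omega(S)=\lim_{R\to\infty}|B_S(R)|^{1/R}=\inf_{R\geq1}|B_S(R)|^{1/R}.
\]
For a finitely generated group $G$, let $\omega(G)$ be the infimum of $\omega(S)$ over the finite generating sets $S$. The group has uniform exponential growth if $\omega(G)>1$. It has non-uniform exponential growth if it grows exponentially and yet $\omega(G)=1$. The first groups of the latter kind were found by J. S. Wilson \cite{W}.

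When $\phi$ is a minimal subshift, $D([[\phi]])$ is simple and finitely generated \cite{M06,BM}, and it is amenable \cite{JM}. H. Matui proved in \cite{M13} that it has exponential growth. For certain Sturmian shifts he also placed it inside a two-generated subgroup of $[[\phi]]$, and deduced that the full group of the ergodic hyperfinite measure-preserving equivalence relation has two topological generators. F. Le Ma\^itre \cite{LM} later expressed the number of topological generators of any ergodic measure-preserving full group in terms of cost. Stronger algebraic results are known for Thompson's group $V$ and its relatives. Every finitely generated simple vigorous group is two-generated \cite{BEH}, even by elements of orders two and three \cite{BDHH}. Recently R. Sauer and E. Schesler \cite{SS} proved that $V$ has non-uniform exponential growth, which gave the first simple group with this property. These theorems do not apply to $D([[\phi]])$, which is amenable and preserves a probability measure on $X$.

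Here we sharpen both results of \cite{M13}, for all minimal subshifts. We prove that for every $\eps>0$ the group $D([[\phi]])$ is generated by an element $a$ of order two and an element $b$ of order three with $\omega(\{a,b\})<1+\eps$. More generally, if $G$ is finitely generated and $D([[\phi]])\subset G\subset[[\phi]]$, then the least number of generators of $G$ is the larger of $2$ and the least number of generators of $G/D([[\phi]])$, and generating sets of this size have growth rates arbitrarily close to $1$ (Theorem \ref{main}). Thus the exponential growth established in \cite{M13} is never uniform (Corollary \ref{nonuniform}). To our knowledge these are the first simple amenable groups shown to have non-uniform exponential growth.

The construction works for the alternating full group of a minimal subshift over any finitely generated group, under a topological analogue of having cost one (Theorem \ref{general}). For free actions this condition is necessary and sufficient for the failure of uniform exponential growth (Theorem \ref{converse}). It holds for free actions of amenable groups and for $V$, and it fails for free measure-preserving actions of non-abelian free groups (Corollary \ref{examples}).

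The growth estimate rests on the bound of L. Bartholdi and A. Erschler \cite{BE12} for inverted orbits of the Grigorchuk group, and on their idea of placing generators far apart in a Schreier graph \cite{BE15}. As in \cite{SS}, we use the two end points of a finite Schreier graph of that group. The group $V$ is isomorphic to its subgroups supported on small clopen sets, so one generating set can serve at every scale. For a subshift these subgroups vary with the scale, and we need a bound on the number of generators that is independent of the subshift (Lemma \ref{coding}). A further construction then reduces this number to two (Proposition \ref{pair}).

\section{Generators of topological full groups}

The aim of this section is a recipe for generating pairs. From now on, $\Gamma$ is a finitely generated group acting minimally and expansively on a Cantor set $X$. Expansive means that the translates of some finite clopen partition separate points, so that $X$ is a subshift over $\Gamma$. Maps are composed from right to left, on the largest possible domain.

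\subsection{Pieces and towers}

A \emph{piece} is a homeomorphism between clopen subsets of $X$ which agrees with an element of $\Gamma$ near each point of its domain. Its range is called a \emph{copy} of its domain. The pieces $X\to X$ form the topological full group $[[\Gamma]]$.

A \emph{tower} with base $U$ is a finite family $(\iota_e)_{e\in F}$ of pieces with domain $U$ and disjoint ranges. We write $(u,e)$ for $\iota_e(u)$, and we take the base to be one of the ranges. The sets $U\times\{e\}$ are the \emph{levels}, the sets $\{u\}\times F$ are the \emph{cells}, and $|F|$ is the \emph{height}. The group $\Sym(F)$ permutes the levels and fixes all other points. In this way we regard it as a subgroup of $[[\Gamma]]$. The elements of order two coming from towers of height two are called \emph{swaps}. The elements of order three coming from towers of height three are called \emph{$3$-cycles}, and we write them in cycle notation.

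The $3$-cycles generate the alternating full group $A(\Gamma)$, which is simple and finitely generated \cite{N}. It contains $\Alt(F)$ for every tower $U\times F$. When $\Gamma=\Z$ acts by a minimal subshift $\phi$, we have $A(\Gamma)=D([[\phi]])$. Indeed, every $3$-cycle is a commutator, and $D([[\phi]])$ is generated by $3$-cycles \cite[Lemma 5.2]{M06}.

For a non-empty clopen set $U$, let $\cP(U)$ be the set of pieces with domain and range in $U$. We call a subset of $\cP(U)$ \emph{closed} if it contains $\id_U$ and is stable under composition, inversion, unions of two pieces with disjoint domains and disjoint ranges, and the operation $\id_{V}\mapsto\id_{U\setminus V}$. The sets $V$ for which $\id_V$ lies in a given closed subset form a Boolean algebra. This algebra contains the domains and ranges of all members of the closed subset.

A set $\Theta\subset\cP(U)$ \emph{generates} $\cP(U)$ if no proper closed subset contains it. It \emph{spans} $U$ if every element of $\cP(U)$ agrees, near each point of its domain, with a (possibly empty) product of elements of $\Theta\cup\Theta^{-1}$. Spanning is the weaker property, since it does not require $\Theta$ to distinguish points.

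\begin{lemma}\label{towers}
Let $U$ be a non-empty clopen set and let $N\in\N$.
\begin{enumerate}
\item If $Y\times\{1,\dots,N\}\subset U$ is a tower with non-empty base, then $U$ can be partitioned into finitely many towers of height at least $N$ whose first levels partition $Y$.
\item $U$ can be partitioned into finitely many towers with heights in $[N,2N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By minimality and compactness, the rest of $U$ is a finite disjoint union of sets $\theta_i(V_i)$, where $\theta_i$ is a piece with domain $V_i\subset Y$. Cut $Y$ into the atoms of the Boolean algebra generated by the $V_i$. Over each atom $V$, add the levels $\theta_i(V)$ for which $V\subset V_i$.

(2) Every orbit meets $U$ in infinitely many points, so $U$ contains a tower as in (1). Apply (1), and divide the tall towers into shorter ones.
\end{proof}

The next lemma stores a clopen partition in a single piece. This is possible because $N!$ exceeds any exponential in $N$.

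\begin{lemma}\label{coding}
If a non-empty clopen set $Y$ is spanned by $k$ pieces, then $\cP(Y)$ is generated by $k+2$ pieces.
\end{lemma}
\begin{proof}
We first check that $\cP(Y)$ is finitely generated. By expansivity, $\cP(X)$ is generated by a finite set $\Theta_0$ consisting of $\id_X$, generators of $\Gamma$, and the identities of the members of a clopen partition. Choose pieces $\pi_1=\id_Y,\pi_2,\dots,\pi_s$ with ranges in $Y$ whose domains partition $X$. Let $\mathcal C\subset\cP(Y)$ be the smallest closed subset containing all $\pi_i\theta\pi_j^{-1}$ with $\theta\in\Theta_0$. The set of $\theta\in\cP(X)$ such that $\pi_i\theta\pi_j^{-1}\in\mathcal C$ for all $i,j$ is closed. For composition, this follows from
\[
\pi_i\theta\theta'\pi_j^{-1}=\bigsqcup_l(\pi_i\theta\pi_l^{-1})(\pi_l\theta'\pi_j^{-1}),
\]
and the other operations are immediate. So this set is all of $\cP(X)$. Taking $i=j=1$ gives $\mathcal C=\cP(Y)$.

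Let $\Theta$ span $Y$. Each of the finitely many generators of $\cP(Y)$ is a disjoint union of restrictions of words in $\Theta\cup\Theta^{-1}$ to clopen sets. Hence there is a finite clopen partition $\mathcal Q$ of $Y$ such that $\Theta\cup\{\id_Q\mid Q\in\mathcal Q\}$ generates $\cP(Y)$. It remains to obtain all the $\id_Q$ from two pieces.

Choose $N$ with $N|\mathcal Q|^{2N}\leq N!$, and partition $Y$ into towers with heights in $[N,2N)$. Let $t$ be the piece which sends each level other than a top one to the next level. Then $B=Y\setminus\ran t$ is the union of the first levels. The name of $x\in B$ is the finite sequence of members of $\mathcal Q$ containing $x,tx,t^2x,\dots$. There are at most $N|\mathcal Q|^{2N}$ names, so we can assign distinct permutations of $\{0,\dots,N{-}1\}$ to distinct names. Let $p_x$ be the permutation assigned to the name of $x$, and define a piece $\psi$ by
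\[
\psi(t^ix)=t^{p_x(i)}x\qquad(x\in B,\ 0\leq i<N).
\]
The domain of $\id_B\,t^{-j}\,\psi\,t^i\id_B$ is $\{x\in B\mid p_x(i)=j\}$. Therefore a closed subset containing $t$ and $\psi$ contains the identity of the set of points with any given name, and the identities of its images under the powers of $t$. Every $Q\in\mathcal Q$ is a union of such images.
\end{proof}

We say that the action is \emph{cheap} if there is $k\in\N$ such that, for every $N\in\N$, some tower of height $N$ has a non-empty base spanned by at most $k$ pieces. This is a clopen analogue of having cost one in the sense of \cite{G}. Every minimal subshift over $\Z$ is cheap, because any non-empty clopen set is spanned by its first return map.

\begin{lemma}\label{exact}
Suppose that the action is cheap. Then there is $k\in\N$ such that for every $N\in\N$ we can find a tower $Y\times\{1,\dots,N\}$, pieces $f_1,\dots,f_k$ generating $\cP(Y)$, and a piece $\zeta$ mapping a clopen subset of $Y$ onto the complement of the tower.
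\end{lemma}
\begin{proof}
Let $k_0$ be the constant in the definition of cheapness. By Lemma \ref{towers}, $X$ is partitioned into towers of height at least $N^2$ whose first levels form a set spanned by $k_0$ pieces. Write the height of each tower as $qN+r$ with $0\leq r<N\leq q$. Let $Y$ be the union, over all towers, of the first $q$ levels. The first $qN$ levels of the towers form a tower $Y\times\{1,\dots,N\}$. Its complement consists of the last $r$ levels, which are a copy of the first $r$ levels. The set $Y$ is spanned by the $k_0$ pieces together with the piece moving one level up inside $Y$. By Lemma \ref{coding} we may take $k=k_0+3$.
\end{proof}

\subsection{Pairs of generators}

We begin with a pair of finite permutations. It is obtained by the familiar method of joining coset diagrams (cf.\ \cite{C}).

\begin{lemma}\label{finite}
For every non-empty finite set $E$, there are a finite set $F\supset E$ with $|F\setminus E|\geq4$ and permutations $\alpha,\beta\in\Alt(F)$ of orders two and three with the following properties.
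\begin{enumerate}
\item $\alpha$ fixes every point of $E$, and $\beta$ fixes a point $*\in F$.
\item One cycle $\gamma$ of $\alpha\beta$ has prime length greater than three and avoids $E$. Every other cycle has length three and contains exactly one point of $E$.
\item $\gamma$ and $\beta$ generate $\Alt(F)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $m=|E|$, and choose $M\geq m$ so that $L=3m+3M+1$ is prime. The set $F$ consists of six points $e,e_1,\dots,e_5$ for each $e\in E$, three points $x_i,y_i,z_i$ for each $i=1,\dots,M$, and a point $*$. Put
\[
\beta=\prod_{e}(e\ e_1\ e_2)(e_3\ e_4\ e_5)\prod_i(x_i\ y_i\ z_i),\qquad
\alpha_0=\prod_e(e_1\ e_3)(e_2\ e_4).
\]
The cycles of $\alpha_0\beta$ are $(e\ e_3\ e_2)$, $(e_1\ e_4\ e_5)$, $(x_i\ y_i\ z_i)$ and $(*)$. Choose an injection $e\mapsto i(e)$ from $E$ to $\{1,\dots,M\}$, and let
\[
\alpha=(*\ x_1)\prod_{i<M}(y_i\ x_{i+1})\prod_e(e_5\ z_{i(e)})\cdot\alpha_0 .
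\]
All the transpositions in this product are disjoint. Multiplying a permutation by a transposition of points from two different cycles merges those cycles. The new transpositions link the cycles $(e_1\ e_4\ e_5)$, $(x_i\ y_i\ z_i)$ and $(*)$ in the pattern of a tree, so they merge them into one cycle $\gamma$ of length $L$. This gives (1) and (2). Since $\alpha\beta$ and $\beta$ are even, so is $\alpha$.

Every cycle of $\beta$ meets $\gamma$, so $\langle\gamma,\beta\rangle$ is transitive. It is primitive, because it contains a cycle of prime length $L>|F|/2$. As $L\leq|F|-3$, Jordan's theorem \cite[Theorem 3.3E]{DM} gives (3).
\end{proof}

Now suppose that we are given the following data.
\begin{itemize}
\item A tower $U\times F$, with complement $Z$.
\item A finite list $\Theta$ of pieces generating $\cP(U)$, and a piece $\zeta$ mapping a clopen subset of $U$ onto $Z$.
\item A subset $E\subset F$ and permutations $\alpha,\beta$ as in Lemma \ref{finite}, where $E$ consists of a point $o$ and distinct points $e(\theta,i)$ for $\theta\in\Theta\cup\{\zeta\}$ and $1\leq i\leq4$.
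\end{itemize}
To treat $\zeta$ like the other pieces, we agree that $(z,e)$ means $z$ when $z\in Z$ and $e\in F$. For $\theta\in\Theta\cup\{\zeta\}$, let $\sigma_\theta$ make the exchanges
\begin{equation}\label{sigma}
(u,e(\theta,1))\leftrightarrow(\theta u,e(\theta,2)),\qquad
(u,e(\theta,3))\leftrightarrow(u,e(\theta,4))\qquad(u\in\dom\theta)
\end{equation}
and fix all other points. This is an even permutation of a tower of height four, so $\sigma_\theta\in A(\Gamma)$. The $\sigma_\theta$ and $\alpha$ have pairwise disjoint supports. Let $\sigma$ be the product of the $\sigma_\theta$. Then $\alpha\sigma$ and $\beta$ are elements of $A(\Gamma)$ of orders two and three.

We shall use an elementary fact, which also underlies the finite generation theorems of \cite{M06,N}. Let $V$ be the set of points moved by both of two bijections $g$ and $g'$. If $V$ is disjoint from $g(V)$ and $g'(V)$, then
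\begin{equation}\label{comm}
[g,g']=gg'g^{-1}g'^{-1}=(x\ \ gx\ \ g'x)_{x\in V}.
\end{equation}

\begin{proposition}\label{pair}
For every $h\in[[\Gamma]]$ supported in $U\times\{o\}$, the group $K=\langle\alpha\sigma h,\beta\rangle$ contains $A(\Gamma)$. In particular, $\alpha\sigma$ and $\beta$ generate $A(\Gamma)$.
\end{proposition}
\begin{proof}
We first show that $K$ contains $\Alt(F)$. Let $w=\alpha\sigma h\beta=\sigma h\cdot\alpha\beta$. On the levels belonging to the cycle $\gamma$, it acts as $\gamma$. On the three levels belonging to the cycle of $\alpha\beta$ through $o$, its cube is the product of $h$, $whw^{-1}$ and $w^2hw^{-2}$, whose supports are disjoint. Every other $w$-orbit passes through a point $(u,e)$ with $e\in E\setminus\{o\}$. We have $w^3(u,e)=\sigma(u,e)$ at such a point, and $w(z)=\sigma(z)$ for $z\in Z$. So these orbits have length $3$, $4$ or $6$. Consequently
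\[
w^{12}=\gamma^{12}\cdot h^4\cdot wh^4w^{-1}\cdot w^2h^4w^{-2}.
\]
Since $h^2=(\alpha\sigma h)^2\in K$, we get $\gamma^{12}\in K$, and hence $\gamma\in K$. By Lemma \ref{finite}, $K$ contains $\Alt(F)$. It then also contains $\tau=\sigma h$.

Let $\theta$ be a piece with domain in $U$ and range in $U$ or in $Z$. For distinct $i,j,l\in F$, put
\[
c_{ijl}(\theta)=\bigl((u,i)\ \ (u,j)\ \ (\theta u,l)\bigr)_{u\in\dom\theta}.
\]
Call $\theta$ \emph{good} if $c_{ijl}(\theta)\in K$. As $\Alt(F)\subset K$, this does not depend on $i,j,l$. Below, $1,\dots,5$ denote distinct points of $F$.

The good elements of $\cP(U)$ form a closed subset. Indeed, $\id_U$ is good, and disjoint unions and complements correspond to products and quotients of commuting $3$-cycles. For inverses, \eqref{comm} gives
\[
[c_{123}(\id_U),c_{451}(\theta)]=c_{124}(\theta^{-1}).
\]
For composition, let $\theta\in\cP(U)$ and $\eta$ be good, where the range of $\eta$ may lie in $Z$. With $g=c_{123}(\theta)$, \eqref{comm} gives
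\[
[g,c_{345}(\eta)^{-1}]=\bigl((\theta u,3)\ \ (u,1)\ \ (\eta\theta u,5)\bigr)_{u\in\dom\eta\theta}.
\]
Conjugating this by $g$ yields $c_{125}(\eta\theta)$, so $\eta\theta$ is good.

Next, every $\theta\in\Theta\cup\{\zeta\}$ is good. Take $1,2,3,4$ outside $E$, and put $e=e(\theta,1)$, $e'=e(\theta,2)$ and $V=U\setminus\dom\theta$. The group $K$ contains
\[
g=\tau\,c_{12e}(\id_U)\,\tau^{-1}=c_{12e'}(\theta)\,c_{12e}(\id_V).
\]
By \eqref{comm}, $[g,c_{e34}(\id_U)]=c_{e13}(\id_V)$. Thus $\id_V$ is good, and therefore so is $\theta$. It follows that all elements of $\cP(U)$ are good. Any piece $\eta$ from a subset of $U$ into $Z$ equals $\zeta\circ(\zeta^{-1}\eta)$, so it is good as well.

Finally, consider an arbitrary $3$-cycle $(p_1v\ \ p_2v\ \ p_3v)_{v\in V}$. Cutting $V$ into clopen parts, we may assume that the range of each $p_s$ lies in a single level or in $Z$. Replacing $V$ by a copy, we may assume $V\subset U$. Choose two levels $i,j$ which miss the three ranges. We have shown that $((v,i)\ \ (v,j)\ \ p_sv)_{v\in V}$ is in $K$ for $s=1,2,3$. These three elements generate the alternating group of a tower of height five, and that group contains the given $3$-cycle.
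\end{proof}

\section{Growth of topological full groups}

We now choose the data of Proposition \ref{pair} so that the generators have small growth rate. We then apply the result to minimal subshifts over $\Z$ and over other groups.

\subsection{Generators of small growth rate}

Let $\mathcal G$ be the first Grigorchuk group, and let $g_1,\dots,g_4$ be its standard generating involutions. It acts by automorphisms of the binary rooted tree, hence on each level $W=\{0,1\}^n$. Put $\rho=1^n$ and $\rho'=1^{n-1}0$. We need three known facts, in which $C>0$ and $\kappa\approx0.7674$ are absolute constants and $R\geq1$.
\begin{enumerate}
\item[(G1)] Apart from loops and multiple edges, the Schreier graph on $W$ is a path with $2^n$ vertices and end points $\rho$ and $\rho'$ \cite[Section 5.1]{BG}.
\item[(G2)] The ball of radius $R$ in $\mathcal G$ has at most $\exp(CR^\kappa)$ elements \cite{B}.
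\item[(G3)] For any $s_1,\dots,s_R\in\{1,g_1,\dots,g_4\}$, the set $\{s_1s_2\cdots s_i(1^\infty)\mid0\leq i\leq R\}$ has at most $CR^\kappa$ elements \cite[Proposition 4.4]{BE12}.
\end{enumerate}
Truncating rays, we get (G3) with $\rho$ in place of $1^\infty$. It also holds for $\rho'$, because changing the last letter commutes with the action on $W$.

Assume that the action of $\Gamma$ is cheap. Let $k$ be as in Lemma \ref{exact}, fix an integer $d\geq0$, and put $J=\{1,\dots,2k+d\}$. The list $\Theta$ below has $4+|J|+k$ entries. We fix $E,F,\alpha,\beta$ for a list of this length. They do not depend on $n$.

For a given $n$, Lemma \ref{exact} provides a tower $Y\times J\times W\times F$ with complement $Z$, generators $f_1,\dots,f_k$ of $\cP(Y)$, and a piece $\zeta$ onto $Z$. We view this tower as $U\times F$ with $U=Y\times J\times W$. We view $\zeta$ as the piece $(y,1,\rho)\mapsto\zeta(y)$. The list $\Theta$ consists of
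\begin{align*}
(y,j,v)&\mapsto(y,j,g_iv)&&(1\leq i\leq4),\\
(y,1,\rho)&\mapsto(y,j,\rho)&&(j\in J),\\
(y,2i-1,\rho')&\mapsto(f_iy,2i,\rho')&&(1\leq i\leq k).
\end{align*}
These pieces generate $\cP(U)$. Indeed, by (G1) the first two kinds give the natural pieces between any two sets $Y\times\{j\}\times\{v\}$. With the third kind we obtain the $f_i$, and hence all of $\cP(Y)$, on each of these sets. Every element of $\cP(U)$ is a disjoint union of compositions of such pieces.

Define $\sigma$ by \eqref{sigma}. For $1\leq l\leq d$, let $h_l$ be any element of $[[\Gamma]]$ supported in a level of the form
\begin{equation}\label{level}
Y\times\{2k+l\}\times\{\rho'\}\times\{e\},\qquad e\in F.
\end{equation}
We also regard $h_l$ as a homeomorphism of $Y$. Put $S=\{\alpha\sigma,\beta,h_1,\dots,h_d\}$.

\begin{proposition}\label{growth}
There is a constant $C'$, depending only on $k$ and $d$, such that
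\[
|B_S(R)|\leq\exp(C'R^\kappa\log R)\qquad\text{for }2\leq R<2^n-1.
\]
In particular, $\omega(S)\to1$ as $n\to\infty$, whatever the choice of the $h_l$.
\end{proposition}
\begin{proof}
Implied constants in this proof depend only on $k$ and $d$. Write $\sigma=\sigma'\sigma''$, where $\sigma'$ is the product of the four factors coming from $g_1,\dots,g_4$. The maps $\alpha\sigma'$ and $\beta$ fix $Z$ pointwise and preserve the $Y$- and $J$-coordinates. On $W\times F$ they act through two elements of $\mathcal G^F\rtimes\Sym(F)$ whose components lie in $\{1,g_1,\dots,g_4\}$. The maps $\sigma''$ and $h_l$ are supported in $Z\cup(Y\times J\times\{\rho,\rho'\}\times F)$.

Let $w$ be a word of length at most $R$ in $S\cup S^{-1}$. Form $\bar w$ by replacing $\alpha\sigma$ with $\alpha\sigma'$ and deleting the letters $h_l^{\pm1}$. By (G2), $\bar w$ has at most $\exp(O(R^\kappa))$ possible values in $\mathcal G^F\rtimes\Sym(F)$.

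The trajectory of a point under a word consists of that point and its successive images as the letters are applied. Call $(v,e)\in W\times F$ \emph{exceptional} if its trajectory under $\bar w$ meets $\{\rho,\rho'\}\times F$. If $(v,e)$ is not exceptional, then $w$ and $\bar w$ agree on all the points $(y,j,v,e)$.

For fixed $e$, the $W$-coordinate is moved by a sequence $s_1,s_2,\dots$ in $\{1,g_1,\dots,g_4\}$ which does not depend on $v$. So $(v,e)$ is exceptional only if $v=s_1\cdots s_i(\rho)$ or $v=s_1\cdots s_i(\rho')$ for some $i$. By (G3) there are $O(R^\kappa)$ exceptional pairs. By (G1) they lie in a set of size $O(R)$ which is independent of $w$. Hence there are $\exp(O(R^\kappa\log R))$ possibilities for the set of exceptional pairs.

It remains to describe $w(x)$ when $x=(y,j,v,e)$ with $(v,e)$ exceptional, or when $x=\zeta(y)$. We assign to the point $\zeta(y)$ the $Y$-coordinate $y$ and the $W$-coordinate $\rho$. Then each letter moves the $W$-coordinate by at most one step along the path. The trajectory of $x$ under $w$ follows the one under $\bar w$ until it first reaches an end of the path. Which end this is does not depend on $y$. Since $R<2^n-1$, the trajectory never visits the other end. There are three cases.
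\begin{itemize}
\item The end is $\rho$. Then the $Y$-coordinate stays equal to $y$. The rest of the trajectory depends on $y$ only through whether $y\in\dom\zeta$.
\item The end is $\rho'$ and $j\in\{2i-1,2i\}$ with $i\leq k$. If $j=2i-1$, the first two coordinates are always $(y,2i-1)$ or $(f_iy,2i)$. Which of them occurs, and the last two coordinates, depend on $y$ only through whether $y\in\dom f_i$. For $j=2i$ the same holds with $f_i^{-1}$ and $\ran f_i$.
\item The end is $\rho'$ and $j=2k+l$. Then $j$ stays constant, and the final $Y$-coordinate is $h_l^m(y)$ with $|m|\leq R$. Neither $m$ nor the last two coordinates depend on $y$.
\end{itemize}
In each case $w(x)$ is specified by an \emph{outcome}. This consists of one of the maps $\id$, $f_i^{\pm1}$, $h_l^m$ to be applied to $y$, together with either the other three coordinates of $w(x)$ or the indication that $w(x)\in Z$. The final $W$-coordinate is within distance $R$ of an end, so there are $O(R^2)$ possible outcomes. For given $w$, the outcome depends only on $(j,v,e)$, or the fact that $x\in Z$, and on which of the $2k+1$ sets $\dom f_i$, $\ran f_i$, $\dom\zeta$ contain $y$.

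Thus the value of $w$ is determined by the value of $\bar w$, the set of exceptional pairs, and a table of $O(R^\kappa)$ outcomes. This proves the bound. The last assertion follows from $\omega(S)\leq|B_S(R)|^{1/R}$ with $R=2^n-2$.
\end{proof}

\begin{theorem}\label{general}
Suppose that the action of $\Gamma$ is cheap. For every $\eps>0$, the group $A(\Gamma)$ is generated by an element $a$ of order two and an element $b$ of order three with $\omega(\{a,b\})<1+\eps$.
\end{theorem}
\begin{proof}
Take $d=0$ and $n$ large, and apply Propositions \ref{pair} and \ref{growth} to $a=\alpha\sigma$ and $b=\beta$.
\end{proof}

\subsection{Minimal subshifts}

Let $(X,\phi)$ be a minimal subshift and write $D=D([[\phi]])$. We recall from \cite[Section 5]{GPS} and \cite[Section 4]{M06} that there is a homomorphism $I:[[\phi]]\to\Z$, the index map, whose kernel is generated by swaps. The first return map on any non-empty clopen set, extended by the identity, has index one.

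\begin{lemma}\label{small}
Let $V\subset X$ be a non-empty clopen set. Every coset of $D$ in $[[\phi]]$ contains an element $h$ supported in $V$. If the coset lies in $\Ker I$, we can arrange that $h^2=1$.
\end{lemma}
\begin{proof}
Choose a tower $V_0\times\{0,1\}\subset V$ with $V_0\neq\emptyset$. The swaps of the towers $V_1\times\{0,1\}$, for clopen $V_1\subset V_0$, form a group $H$ of exponent two.

Let $\tau$ be any swap, and suppose that it exchanges $x$ and $x'$. Choose $v\in V_0$ in the orbit of $x$. The points $x,x',(v,0),(v,1)$ lie in one cell of some tower, and a permutation of its levels sends $x,x'$ to $(v,0),(v,1)$. Since $\phi$ acts freely, this permutation conjugates the part of $\tau$ supported in any sufficiently small $\tau$-invariant clopen neighbourhood of $\{x,x'\}$ into $H$. By compactness, $\tau$ is a product of conjugates of elements of $H$. Hence $\Ker I=HD$. Multiplying by powers of the first return map on $V$, we reach all the other cosets.
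\end{proof}

\begin{theorem}\label{main}
Let $(X,\phi)$ be a minimal subshift and let $\eps>0$.
\begin{enumerate}
\item $D([[\phi]])$ is generated by an element $a$ of order two and an element $b$ of order three with $\omega(\{a,b\})<1+\eps$.
\item Let $G$ be a finitely generated group with $D([[\phi]])\subset G\subset[[\phi]]$. Let $r$ be the least number of generators of the abelian group $G/D([[\phi]])$, and put $d=\max\{2,r\}$. Then the least number of generators of $G$ is $d$, and $G$ has a generating set of $d$ elements with growth rate less than $1+\eps$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The action is cheap and $A(\Z)=D$, so this is a case of Theorem \ref{general}.

(2) Since $G$ is not abelian and maps onto $G/D$, it needs at least $d$ generators. Choose $d$ cosets generating $G/D$. By the Euclidean algorithm, we may assume that all but the first have index zero. Carry out the construction of Section 3.1 with this $d$. By Lemma \ref{small}, the cosets have representatives $h_1,\dots,h_d$ supported in the levels \eqref{level}, where we take $e=o$ for $l=1$ and $e=*$ for $l\geq2$. We may also assume $h_2^2=1$. Put
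\[
S'=\{\alpha\sigma h_1,\ \beta h_2,\ h_3,\dots,h_d\}\subset G.
\]
As $\beta$ and $h_2$ have disjoint supports, $(\beta h_2)^4=\beta$. By Proposition \ref{pair}, $\langle S'\rangle$ contains $D$. It also maps onto $G/D$, so it equals $G$. Finally, $B_{S'}(R)\subset B_S(2R)$, whence $\omega(S')\leq\omega(S)^2$. By Proposition \ref{growth} this is less than $1+\eps$ for large $n$.
\end{proof}

\begin{corollary}\label{nonuniform}
For every minimal subshift $(X,\phi)$, the simple amenable group $D([[\phi]])$ has non-uniform exponential growth. So does every finitely generated subgroup of $[[\phi]]$ containing it.
\end{corollary}
\begin{proof}
The growth is exponential by \cite[Corollary 2.5]{M13}. It is not uniform by Theorem \ref{main}.
\end{proof}

The proof of \cite[Theorem 3.2]{M13} shows that, for a Sturmian shift, $D([[\phi]])$ is dense in the full group of the ergodic hyperfinite measure-preserving equivalence relation. Hence the two topological generators in that theorem can be chosen to have orders two and three and growth rate less than $1+\eps$.

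\subsection{Actions of other groups}

We finish by showing that, for free actions, the hypothesis of Theorem \ref{general} cannot be weakened. If the action is free, a set of pieces spans $Y$ as soon as any two points of $Y$ in the same orbit are connected by a product of these pieces and their inverses.

Consider a partition of $X$ into finitely many towers $V\times F$, each equipped with a finite set $T\subset\Gamma$. For a cell $C=\{v\}\times F$ put $\partial C=Tv$. Call two cells $C,C'$ adjacent if $\partial C$ meets $C'$ or $\partial C'$ meets $C$. We call this structure an \emph{$\eps$-tiling} if $|T|<\eps|F|$ for every tower, and any two cells in the same orbit are joined by a chain of adjacent cells.

\begin{lemma}\label{tiling}
A free action which has an $\eps$-tiling for every $\eps>0$ is cheap.
\end{lemma}
\begin{proof}
Given $N$, take an $\eps$-tiling with $\eps=1/(2N)$. Let $Y$ be the union, over all its towers, of the first $\lfloor|F|/N\rfloor$ levels. Then $Y$ is the base of a tower of height $N$. Since orbits are infinite, some $T$ is non-empty, and so $Y\neq\emptyset$. Let $t$ be the piece moving one level up inside $Y$. It connects the points of $Y\cap C$ for each cell $C$.

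We have $\lfloor|F|/N\rfloor\geq2|T|$. So in each tower we can assign to the elements $g\in T$ distinct levels inside $Y$, none of them the first. On the level assigned to $g$, let $\pi(v,e)$ be the first point of the cell containing $gv$. On the first levels contained in $Y$, let $\pi$ be the identity. The domain of $\pi$ is a clopen subset of $Y$. Partition it into clopen sets $V_1,\dots,V_s$, on each of which $\pi$ is given by one element of $\Gamma$. Send $x\in V_i$ to the point of its $\pi$-fibre which lies in $V_{i'}$ for the least possible $i'>i$, if there is one. This defines a piece $t'$ which connects each fibre of $\pi$.

For a cell $C$ with first point $x$, put $\widehat C=(Y\cap C)\cup\pi^{-1}(x)$. This set is connected by $t$ and $t'$, because $x$ belongs to both of its parts when $Y\cap C\neq\emptyset$. If $C$ and $C'$ are adjacent, then $\widehat C$ meets $\widehat{C'}$. Hence $t$ and $t'$ span $Y$.
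\end{proof}

\begin{theorem}\label{converse}
Let a finitely generated group $\Gamma$ act freely, minimally and expansively on a Cantor set. The following are equivalent.
\begin{enumerate}
\item The action is cheap.
\item For every $\eps>0$, the group $A(\Gamma)$ is generated by an element of order two and an element of order three with growth rate less than $1+\eps$.
\item $A(\Gamma)$ does not have uniform exponential growth.
\item For every $\eps>0$, there is a finite set $S\subset[[\Gamma]]$ with $\omega(S)<1+\eps$ such that $\langle S\rangle$ has the same orbits as $\Gamma$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1)$\Rightarrow$(2) is Theorem \ref{general}, and (2)$\Rightarrow$(3) is clear. (3)$\Rightarrow$(4) holds because $A(\Gamma)$ has the same orbits as $\Gamma$.

For (4)$\Rightarrow$(1) we build an $\eps$-tiling by the standard procedure of removing balls with small boundary. Choose $R$ with $|B_S(R)|<(1+\eps)^R$. Make $X$ into a graph by joining $x$ to $sx$ for $s\in S$. By freeness, each element of $B_S(2R)$ either fixes a neighbourhood of a given point pointwise or moves a neighbourhood off itself. So there is a clopen partition $X_1,\dots,X_p$ of $X$ such that distinct points of the same part are at distance greater than $2R$.

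We construct the cells in $p$ steps. At step $i$, let $X'$ be the set of points not yet in a cell, and let $B(x,r)$ denote balls in the subgraph induced on $X'$. For $x\in X_i\cap X'$ we have $|B(x,R)|<(1+\eps)^R$. Hence there is a least $r$ with $0\leq r<R$ and
\[
|B(x,r+1)|<(1+\eps)|B(x,r)|.
\]
Declare $C=B(x,r)$ to be a cell, with $\partial C=B(x,r+1)\setminus C$. Then $|\partial C|<\eps|C|$. Cells made at the same step are disjoint, and no edge joins them.

By induction $X'$ is clopen, and the finite subsets of $\Gamma$ carrying $x$ onto $C$ and onto $\partial C$ depend on $x$ in a locally constant way. So after $p$ steps we have the cells of finitely many towers partitioning $X$. An edge between two different cells has an end point in the boundary of the earlier one. Thus any two cells in one orbit are joined by a chain of adjacent cells, and Lemma \ref{tiling} applies.
\end{proof}

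A free action on a Cantor set is almost finite if, for every finite set $S\subset\Gamma$ and every $\eps>0$, the space can be partitioned into finitely many towers whose cells satisfy $|SC\setminus C|<\eps|C|$ (see \cite[Theorem 10.2]{K}). E. Glasner and C. Liu \cite{GL} recently proved that every free action of a countably infinite amenable group on a Cantor set is almost finite.

\begin{corollary}\label{examples}
Let a finitely generated group $\Gamma$ act minimally and expansively on a Cantor set $X$.
\begin{enumerate}
\item The conclusion of Theorem \ref{general} holds if the action is free and $\omega(\Gamma)=1$, if it is free and almost finite, or if $X$ contains two disjoint copies of itself.
\item If the action is free and preserves a probability measure whose orbit equivalence relation has cost greater than one, then $A(\Gamma)$ has uniform exponential growth.
\end{enumerate}
\end{corollary}
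\begin{proof}
(1) In the first case, condition (4) of Theorem \ref{converse} holds with $S\subset\Gamma$. In the second, take for $S$ a symmetric generating set of $\Gamma$ and put $\partial C=SC\setminus C$. After refining the towers this is an $\eps$-tiling. In the third, $X$ contains towers of every height whose levels are copies of $X$. These levels are spanned by as many pieces as $\Gamma$ has generators.

(2) Let $\mu$ be the measure. Suppose that $Y$ is the base of a tower of height $N$ and is spanned by $k$ pieces. These pieces, together with pieces into $Y$ whose domains partition $X\setminus Y$, generate the orbit equivalence relation. So its cost is at most $k\mu(Y)+1\leq1+k/N$. A cheap action therefore has cost at most one, and the claim follows from Theorem \ref{converse}.
\end{proof}

Part (1) covers all free minimal subshifts over $\Z^m$ and, by \cite{GL}, over all finitely generated amenable groups. Applied to $V$ acting on $\{0,1\}^\N$, it recovers the non-uniform growth proved in \cite{SS}, now with generators of orders two and three. Part (2) is in the spirit of the bounds relating cost and uniform non-amenability in \cite{LPV}. It applies to measure-preserving free minimal subshifts over the free group of rank $m\geq2$, whose cost is $m$ \cite{G}. We do not know whether the implication (3)$\Rightarrow$(1) of Theorem \ref{converse} remains true for actions which are not free.

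\end{document}
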